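\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\MR}{\mathfrak M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\tr}{\mathsf t}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Var}{Var}

\title{Higher Order Fluctuation Expansions for a Lattice Model\\ with Nonlinear Hydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

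\begin{document}
\maketitle

\begin{abstract}
Edgeworth expansions of every order are proved for the non-equilibrium density fluctuations of the conservative Ginzburg--Landau model with a uniformly convex potential, in every dimension $d$. Each rescaled cumulant converges to the value predicted by macroscopic fluctuation theory, at the rate $N^{-\min(d,2)+\alpha}$ for every $\alpha>0$. The nonlinear SPDE of fluctuating hydrodynamics, with noise intensity $\eps$ and correlation length $\delta$, has the same limiting cumulants when $\delta$ and $\eps\delta^{-d}$ are polynomially small. Consequently, this SPDE approximates the standardized microscopic fluctuations beyond the Gaussian order. The proof uses neither duality nor smallness of the interaction or of the time horizon.
\end{abstract}

\noindent\textbf{MSC 2020}: 60K35, 60H15, 60F05, 82C22.

\tableofcontents

\section{Introduction}

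Fluctuating hydrodynamics describes a diffusive system on $N^d$ sites by adding a conservative noise of intensity $\eps=N^{-d}$ to its hydrodynamic equation. The linearization of this SPDE gives the central limit theorem. One reason to keep the nonlinearity is the expectation that it also gives the terms which come after the Gaussian one. Gess, Wu and Zhang \cite{GWZ} point out that a proof requires higher order expansions for both the SPDE and the microscopic system, and they derive such expansions for a class of SPDEs. In this paper we expand both sides, and match the expansions, for a locally interacting system with a nonlinear hydrodynamic equation.

The system is the Ginzburg--Landau model of \cite{GPV} on $\T^d_N=(N^{-1}\mathbb Z/\mathbb Z)^d$,
\begin{equation}\label{GL}
d\phi=\Delta_N\big(V'(\phi)-H\big)dt+dM,\qquad \phi(0)\sim\bigotimes_{x\in\T^d_N}\nu_{\lambda_0(x)}.
\end{equation}
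Here $\Delta_N$ is the lattice Laplacian, $M(t,x)=\sqrt2N\sum_{j=1}^d(B_j(t,x)-B_j(t,x-e_j/N))$ for independent Brownian motions $B_j(\cdot,x)$, and
\[
\nu_\lambda(dy)=e^{\lambda y-V(y)-\Psi(\lambda)}dy
\]
is a probability measure. The potential $V$ is uniformly convex, the profile $\lambda_0$ is smooth, and $H$ is an external field, which may be zero. With $\Phi=(\Psi')^{-1}$ and $\theta=(\lambda_0,H)$, the hydrodynamic limit $\rho=\rho^\theta$ solves
\begin{equation}\label{hydro}
\partial_t\rho=\Delta(\Phi(\rho)-H),\qquad\rho(0)=\Psi'(\lambda_0).
\end{equation}
The corresponding equation of fluctuating hydrodynamics on $\T^d$ is
\begin{equation}\label{SPDE}
\partial_tu=\Delta\big(\Phi(u)-\eta_\delta*H\big)+\sqrt{2\eps}\,\nabla\cdot(\eta_\delta*\xi),\qquad u(0)=\eps\sum_{x\in\T_N^d}\phi(0,x)\eta_\delta(\cdot-x),
\end{equation}
where $\xi$ is a vector-valued space time white noise independent of $\phi(0)$, $\eta_\delta$ is the mollifier of Section \ref{ssec:noise}, and $\delta=N^{-\gamma}$ for a fixed $\gamma\in(0,1)$.

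We fix times $0=t_0<\dots<t_m=T$ and smooth functions $\varphi_i$ on $\T^d$, and consider
\[
F=\sum_{i=0}^m\eps\sum_{x}\phi(t_i,x)\varphi_i(x),\qquad \hat F=\sum_{i=0}^m\int u(t_i)\varphi_i,\qquad \cF(\theta)=\sum_{i=0}^m\int\rho^\theta(t_i)\varphi_i .
\]
Macroscopic fluctuation theory \cite{MFT} predicts that the cumulants of $F$ are generated by
\begin{equation}\label{Lambda}
\Lambda(z;\theta)=\sup_{\theta'}\{z\cF(\theta')-I(\theta'|\theta)\},
\end{equation}
where the supremum is over the space $\Theta$ of smooth data in Hypothesis H2, and $I$ is the large deviation cost (see \cite{DV})
\[
I(\theta'|\theta)=\int_{\T^d}\big[\Psi(\lambda_0)-\Psi(\lambda_0')-\Psi'(\lambda_0')(\lambda_0-\lambda_0')\big]+\frac14\int_0^T\!\!\int_{\T^d}|\nabla(H'-H)|^2 .
\]
By Lemma \ref{lem:MFT}, $\Lambda$ has an asymptotic expansion $\Lambda(z;\theta)\sim\sum_{k\ge1}c_k(\theta)z^k/k!$ at $z=0$. We write $\kappa_k$ for the $k$-th cumulant and set
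\[
\omega=N^{-\min(d,2)},\qquad\hat\omega=\eps\delta^{-d}=N^{-d(1-\gamma)} .
\]
Hypotheses H1--H3 are stated in Section \ref{ssec:hyp}.

\begin{theorem}[Cumulants]\label{thm1}
Let $d\ge1$ and assume H1 and H2. For every $k\geq1$ and $\alpha>0$ there is a constant $C$ such that, for all $N$,
\[
\big|\eps^{1-k}\kappa_k(F)-c_k(\theta)\big|\le CN^\alpha\omega,\qquad
\big|\eps^{1-k}\kappa_k(\hat F)-c_k(\theta)\big|\le CN^\alpha\hat\omega .
\]
\end{theorem}

By polarization, the theorem covers all joint space-time cumulants of the density field. The exponent $2$ in $\omega$ cannot be increased: for $V(y)=y^2/2$ and $\theta=0$, the two-time covariance involves $e^{t\Delta_N}$ instead of $e^{t\Delta}$. The scaling regime for \eqref{SPDE} does not depend on $k$, and it includes every power $\delta=N^{-\gamma}$ above the lattice spacing. For comparison, the strong expansion of order $n$ for the conservative equation in \cite{GWZ} assumes $\eps\delta^{-d(n+1)}\to0$.

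Let $Y=(F-\E F)/\sqrt{\Var F}$ and $\mathsf k_k=\eps^{1-k/2}\kappa_k(Y)$. Under H3 we have $c_2>0$, so that $\mathsf k_k=c_kc_2^{-k/2}+O(N^\alpha\omega)$. Define polynomials $\mathcal E_j$ by the formal identity
\[
\sum_{j\ge0}s^j\mathcal E_j(x)=\exp\Big(\sum_{k\ge3}s^{k-2}\,\mathsf k_k\,\frac{x^k}{k!}\Big),
\]
and let $\mathsf N$ be the standard normal distribution function. Define $\hat Y$ and $\hat{\mathcal E}_j$ in the same way from $\hat F$.

\begin{theorem}[Edgeworth expansion]\label{thm2}
Let $d\geq1$ and assume H1--H3. For every $n\ge0$ there is a constant $C$ such that, for large $N$,
\begin{equation}\label{edge}
\sup_{y\in\mathbb R}\Big|\Prob(Y\le y)-\sum_{j=0}^n\eps^{\frac j2}\,\mathcal E_j(-\partial_y)\mathsf N(y)\Big|\le C\eps^{\frac{n+1}2}.
\end{equation}
The same holds with $\hat Y$ and $\hat{\mathcal E}_j$.
\end{theorem}

In particular, if $c_3\ne0$, the Kolmogorov distance $d_K$ from $Y$ to the standard Gaussian is exactly of order $\eps^{1/2}$. The nonlinear SPDE does better.

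\begin{theorem}[Accuracy of fluctuating hydrodynamics]\label{thm3}
Let $d\geq1$ and assume H1--H3. For every $\alpha>0$ there is a constant $C$ such that, for large $N$,
\begin{align}
d_K(Y,\hat Y)&\le CN^\alpha\eps^{\frac12}(\omega+\hat\omega),\label{cmp1}\\
d_K\big(\eps^{-\frac12}(F-\E F),\,\eps^{-\frac12}(\hat F-\E\hat F)\big)&\le CN^\alpha(\omega+\hat\omega).\label{cmp2}
\end{align}
\end{theorem}

The bound \eqref{cmp1} improves on $\eps^{1/2}$ by a power of $N$ in every dimension. The bound \eqref{cmp2} does so for $d\le3$ and $\gamma<1/2$. Each observable is centered by its own mean, and the means are compared by the case $k=1$ of Theorem \ref{thm1}. The proof uses the convexity of $V$ and the Brownian noise in \eqref{GL}. It does not cover exclusion or zero-range processes.

The main difficulty is the amount of cancellation. The $k$-th moment of $F-\E F$ is typically of size $\eps^{k/2}$, whereas we have to identify a term of size $\eps^{k-1}$. We write cumulants as sums over trees of Malliavin derivatives. These derivatives solve equations $\partial_th=\Delta_N(ah+f)$ with the rough coefficient $a=V''(\phi)$, and trees of all sizes require maximal $L^p$-regularity for all $p$. Ellipticity gives this only for $p$ near $2$. We obtain it for all $p$, with an arbitrarily small polynomial loss, by homogenization. The corrector is built from two auxiliary diffusions whose laws are exactly product measures at each time, so no mixing estimate is needed.

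The second difficulty is to identify the limits. We split $F=L+R$, where $L$ is linear in the initial field and the noise, and show that the gradient of $R$ is of size $\omega^{1/2}$. Every tree has two leaves, so the cumulants of $R$ gain a factor $\omega$. Cumulants containing $L$ are derivatives in $\theta$ of cumulants of lower order. This yields a recursion in $k$, and the coefficients of \eqref{Lambda} satisfy the same recursion.

\subsection{Applications}
Section \ref{sec:app} gives $c_2$ and $c_3$ in terms of two linear parabolic equations. The formula for $c_3$ has a static part and a dynamic part proportional to $\Phi''$. Higher correlation functions of this kind have been derived in the physics literature from effective field theory, see Delacr\'etaz and Mishra \cite{DM}. For \eqref{GL}, Theorem \ref{thm1} justifies the macroscopic calculation at every order, in and out of equilibrium.

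\subsection{Comments on the literature}
The hydrodynamic limit of \eqref{GL} is proved in \cite{GPV,Yau}, its large deviations in \cite{DV}, and quantitative versions of the limit in \cite{DMOW}. Chang and Yau \cite{CY} proved the non-equilibrium central limit theorem for $d=1$. For exclusion-type systems in $d\le3$, Gaussian limits are due to Jara and Menezes \cite{JM} and, with nonlinear diffusion, to Landim and Sethuraman \cite{LS}. A large deviation principle does not by itself imply convergence of cumulants, since these are derivatives of the generating function.

For the symmetric simple exclusion process, Dirr, Fehrman and Gess \cite{DFG} matched the Gaussian fluctuations and the large deviations with those of a nonlinear SPDE. Gess and Konarovskyi \cite{GK1,GK2} obtained Gaussian approximations with errors down to $N^{-\min(d/2,2)}$. Approximations by Dean--Kawasaki equations beyond the Gaussian order are known for independent and weakly interacting particles \cite{CF,CFIR,DKP}. Cumulants of all orders have been controlled for mean-field systems \cite{Due,BD} and for hard spheres at low density \cite{BGSS}. We know of no published result which identifies the higher cumulants for a locally interacting system with nonlinear diffusive hydrodynamics.

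Several tools are taken from earlier work. The cumulant formula is that of Nourdin and Peccati \cite{NP}, and it is used in the spirit of \cite{Cha,Due}. Studying a convex lattice model by homogenizing its linearization goes back to Naddaf and Spencer \cite{NS}; see Armstrong and Dario \cite{AD} for Langevin dynamics. Gaining regularity from homogenization is the idea of Avellaneda and Lin \cite{AL}. Passing from a nonlinear equation to its linearization through difference quotients and the Meyers estimate \cite{Mey} appears in \cite{AFK}. The comparison with time-dependent local Gibbs measures follows Yau \cite{Yau}, although we use a coupling instead of entropy.

\subsection{Structure of the paper}
Section \ref{sec:pre} contains the notation and the hypotheses. Maximal regularity is proved in Section \ref{sec:MR}. Section \ref{sec:MFT} derives the recursion for the coefficients $c_k$. Section \ref{sec:crit} gives a criterion for the convergence of cumulants and for the Edgeworth expansion. It is verified for the lattice model in Section \ref{sec:lat} and for the SPDE in Section \ref{sec:spde}, where the proofs of the theorems are completed. Section \ref{sec:app} contains explicit formulas.

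\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
We write $\la f,g\ra$ for $\eps\sum_xf(x)g(x)$ on $\T_N^d$ and for $\int fg$ on $\T^d$. The norm $\|\cdot\|_p$ is the associated $L^p$-norm, in space or in space-time according to the function. On the lattice, $\nabla$ is the forward difference multiplied by $N$, and $\Delta=\Delta_N$. Smooth functions are identified with their restrictions to the lattice.

The notation $\lesssim$ hides constants independent of $N$. For a random $X$ and a deterministic $b>0$, we write $|X|\prec b$ or $X=O_\prec(b)$ if
\[
(\E|X|^q)^{1/q}\le C_{q,\alpha}N^\alpha b\qquad\text{for all }q<\infty,\ \alpha>0 .
\]
This relation is stable under products and under maxima over polynomially many variables. An estimate between norms written with $\prec$ holds for all arguments simultaneously, with a random constant which is $\prec1$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$.

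The kernel $\mathsf p_t$ of $e^{t\Delta}$ on the unit lattice $\mathbb Z^d$ satisfies, by integration by parts in its Fourier representation,
\begin{equation}\label{heat}
|\nabla^j\mathsf p_t(x)|\le C_{j,n}(1+t)^{-\frac{d+j}2}\big(1+|x|/\sqrt{1+t}\big)^{-n},\qquad j,n\ge0 .
\end{equation}
If $\mu_k$ are the eigenvalues of $-\Delta_N$, then
\begin{equation}\label{green}
\eps\sum_k(1+\mu_k)^{-1}\lesssim\omega\log N .
\end{equation}

\subsection{Assumptions}\label{ssec:hyp}
\begin{description}
\item[Hypothesis H1] $V\in C^\infty(\mathbb R)$, $0<c_-\le V''\le c_+$, and $V^{(j)}$ is bounded for each $j\ge3$.
\item[Hypothesis H2] $\varphi_i\in C^\infty(\T^d)$, and $\theta$ belongs to the Fr\'echet space $\Theta$ of pairs $(\lambda_0,H)$ such that $\lambda_0\in C^\infty(\T^d)$ and $H$ is smooth up to the boundary on each $(t_{i-1},t_i)\times\T^d$.
\item[Hypothesis H3] For some $i\ge1$, the function $\varphi_i$ is not constant.
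\end{description}
The ratio $c_+/c_-$ is arbitrary. All estimates below are uniform for $\theta$ in bounded subsets of $\Theta$.

We have $\int V'd\nu_\lambda=\lambda$. The Brascamp--Lieb and Cram\'er--Rao inequalities give $\Phi'\in[c_-,c_+]$. The centered measures $\nu_\lambda$ are uniformly sub-Gaussian, so $\Psi''$, $\Phi'$ and all their derivatives are bounded.

Let $\tr_\lambda$ be the increasing map which sends the standard Gaussian to $\nu_\lambda$. By Caffarelli's theorem \cite{Caf}, $\tr_\lambda'\le c_-^{-1/2}$. Hence $\nu_\lambda$ satisfies the $L^1$- and $L^2$-Poincar\'e inequalities uniformly in $\lambda$. The identity $\tr_\lambda''(y)=\tr_\lambda'\big((V'(\tr_\lambda)-\lambda)\tr_\lambda'-y\big)$ shows that all derivatives of $\tr_\lambda$ grow at most polynomially, locally uniformly in $\lambda$.

Writing $\nu_\lambda$ also for the density, define the Stein kernel $\tau_\lambda$ by $\tau_\lambda(y)\nu_\lambda(y)=\int_y^\infty(y'-\Psi'(\lambda))\nu_\lambda(dy')$. Then $\partial_\lambda\nu_\lambda+(\tau_\lambda\nu_\lambda)'=0$, and so
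\begin{equation}\label{stein}
\partial_\lambda\tr_\lambda=\tau_\lambda\circ\tr_\lambda,\qquad\int\tau_\lambda\,d\nu_\lambda=\Psi''(\lambda).
\end{equation}
The kernel is bounded and Lipschitz, uniformly in $\lambda$. Indeed, the mode $y_0$ of $\nu_\lambda$ satisfies $|y_0-\Psi'(\lambda)|\lesssim1$, and $\nu_\lambda(y+s)\le\nu_\lambda(y)e^{-c_-(y-y_0)s-c_-s^2/2}$ for $y\ge y_0$ and $s\ge0$. A symmetric bound holds to the left of $y_0$. Insert these bounds in the definition of $\tau_\lambda$, and then in the identity $\tau_\lambda'(y)\nu_\lambda(y)=\int_y^\infty(1-V''\tau_\lambda)d\nu_\lambda$.

\subsection{The regularized noise}\label{ssec:noise}
Let $\eta$ be an even Schwartz function whose Fourier transform has compact support and equals $1$ near the origin. Let $\eta_\delta$ be the periodization of $\delta^{-d}\eta(\cdot/\delta)$. For smooth $f$, the difference $\eta_\delta*f-f$ is $O(N^{-D})$ for every $D$, together with its derivatives. Equation \eqref{SPDE} has a unique variational solution in $H^{-1}(\T^d)$ by monotonicity \cite{LR}. When discussing \eqref{SPDE}, we write $M=\sqrt{2\eps}\int_0^\cdot\nabla\cdot\xi$. In both models, $\int\la g,dM\ra$ is Gaussian with variance $2\eps\|\nabla g\|_2^2$ for deterministic $g$.

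\subsection{The linearized equation}
Let $a:[0,T]\times\T_N^d\to[c_-,c_+]$ be measurable. We consider
\begin{equation}\label{lin}
\partial_th=\Delta(ah+f)+S .
\end{equation}
Let $K^+f$ be the solution with $S=0$ and $h(0)=0$. Let $K^-f$ solve $-\partial_th=\Delta(ah+f)$ with $h(T)=0$. Set
\[
\MR(a)=1+\max_\pm\|K^\pm\|_{L^\infty\to L^\infty}.
\]
We have $K^-f=\Delta g$, where $-\partial_tg=a\Delta g+f$ and $g(T)=0$. Testing \eqref{lin} with $g$ shows that $K^-$ is the adjoint of $K^+$. The $H^{-1}$ energy estimate and the Riesz--Thorin theorem therefore give
\begin{equation}\label{Kp}
\|K^\pm\|_{L^2\to L^2}\le c_-^{-1},\qquad\|K^\pm\|_{L^p\to L^p}\le\MR(a)\lesssim N^{d+2}\quad(1\le p\le\infty).
\end{equation}
The last bound holds because the homogeneous equation is a forward Kolmogorov equation, and hence contracts $L^1$. By a Neumann series,
\begin{equation}\label{pert}
\|a'-a\|_\infty\MR(a)\le\tfrac12\quad\Longrightarrow\quad\MR(a')\le2\MR(a).
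\end{equation}
The general solution of \eqref{lin} is
\begin{equation}\label{gen}
h=v+K^+\big(f+(a-1)v\big),\qquad\text{where }\partial_tv=\Delta v+S,\ v(0)=h(0).
\end{equation}
Formula \eqref{gen} and the $L^2$-bound in \eqref{Kp} hold on $\T^d$ as well.

\section{Maximal regularity along the microscopic dynamics}\label{sec:MR}

We will need to perturb $\theta$ in directions which are not smooth, so we work with more general data.

\begin{definition}
A pair $(\lambda,J)$ of functions on $[0,T]\times\T_N^d$ is \emph{admissible} with constant $C_0$ if $\lambda$ is continuous in $t$, $\partial_t\lambda$ and $J$ are piecewise continuous in $t$, and
\[
|\lambda|+|\partial_t\lambda|+|\nabla\lambda|\le C_0,\qquad|\partial_t\Psi'(\lambda)-\Delta\lambda-J|\le C_0N^{-2}.
\]
We put $\bar a=1/\Psi''(\lambda)$. The associated process solves $d\phi=(\Delta V'(\phi)+J)dt+dM$, with $\phi(0,x)=\tr_{\lambda(0,x)}(\zeta_x)$ for independent standard Gaussians $\zeta_x$.
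\end{definition}

Equation \eqref{GL} corresponds to $\lambda=\Phi(\rho^\theta)$ and $J=-\Delta_NH$, in which case $\bar a=\Phi'(\rho^\theta)$.

\begin{theorem}\label{thm:MR}
For admissible data, $\MR(\bar a)\prec1$ and $\MR(V''(\phi))\prec1$. The constants depend only on $V$, $d$, $C_0$ and an upper bound for $T$.
\end{theorem}

\subsection{Deterministic estimates}
In this subsection we use microscopic units: the lattice spacing is $1$, and time runs over $[0,N^2T]$. The constant $\MR$ is not affected. Functions are extended periodically to $\mathbb Z^d$, and by zero outside the time interval. For $z=(t,x)$, let $|z|=|t|^{1/2}+|x|$. For $1\le\ell\le N$, put $A_\ell=e^{\ell^2\Delta}$ and
\[
\|h\|_{p,\ell}=\sup_{z_0}\Big(\ell^{-d-2}\int_{|z-z_0|\le\ell}|h|^p\Big)^{1/p},
\]
where the integral includes the sum over $x$. We use this norm also for larger scales, and note that $\|h\|_{p,L}\lesssim\|h\|_{p,\ell}$ for $L\geq\ell$.

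\begin{lemma}\label{lem:meyers}
There is $p_0\in(2,4]$, depending only on $d$ and $c_\pm$, such that for $p\in\{2,p_0\}$ every solution of \eqref{lin} satisfies
\[
\|h\|_{p,\ell}\lesssim\|A_\ell h\|_{p,\ell}+\|f\|_\infty+\|h(0)\|_\infty+\ell^2\log N\,\|S\|_\infty .
\]
The same estimate holds on every initial time interval.
\end{lemma}

\begin{proof}
Let $a_0=(c_-+c_+)/2$ and $b=a/a_0-1$, so that $|b|\le b_0<1$ with $b_0=(c_+-c_-)/(c_++c_-)$. Duhamel's formula gives, on the time interval,
\begin{equation}\label{split}
h=A_\ell h+\mathcal T(bh+f/a_0)+(1-A_\ell)v .
\end{equation}
Here $\partial_tv=a_0\Delta v+S$, $v(0)=h(0)$, and $\mathcal T$ is the space-time convolution with $k(t,\cdot)=1_{t>0}\,a_0\Delta(\mathsf p_{a_0t}-\mathsf p_{a_0t+\ell^2})$. By \eqref{heat}, the operator $(1-A_\ell)e^{a_0t\Delta}$ has norm $\lesssim\min(1,\ell^2/t)$ on $L^\infty$. Thus the last term of \eqref{split} is bounded by the last two terms of the claim. Splitting the time integral at $\ell^2$, we also obtain from \eqref{heat} that $\int|k(z)||z|\lesssim\ell$.

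The Fourier multiplier of $\mathcal T$ has modulus at most $1$. Moreover, $\mathcal T$ is bounded on $L^4(\mathbb R\times\mathbb Z^d)$ uniformly in $\ell$, by maximal $L^p$-regularity for symmetric Markov semigroups \cite{Lam}. By interpolation, we can choose $p_0$ and $b_1<1$ such that $b_0\|\mathcal T\|_{L^p\to L^p}\le b_1$ for $p\in\{2,p_0\}$.

Let $L=R\ell$. Let $w$ be a cutoff which equals $1$ for $|z|\le L$, vanishes for $|z|\geq2L$, and satisfies $|w(z)-w(z')|\lesssim|z-z'|/L$. Put $n=\sup_{z_0}L^{-(d+2)/p}\|w(\cdot-z_0)h\|_{L^p}$, which is finite and comparable to $\|h\|_{p,L}$. The function $w-w(\cdot-y)$ is $O(|y|/L)$ and is supported in two balls of radius $2L$. By Minkowski's inequality,
\[
L^{-\frac{d+2}p}\|w\mathcal TG-\mathcal T(wG)\|_{L^p}\lesssim L^{-1}\|G\|_{p,L}\int|k(y)||y|\lesssim R^{-1}\|G\|_{p,L}.
\]
Multiplying \eqref{split} by the translates of $w$, we get
\[
n\le(b_1+C/R)\,n+C\big(\|A_\ell h\|_{p,L}+\|f\|_\infty+\|(1-A_\ell)v\|_\infty\big).
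\]
Fix $R$ so large that the first term can be absorbed. The norms at the scales $\ell$ and $R\ell$ are then equivalent.
\end{proof}

The next result shows that an approximate corrector at a single scale implies maximal regularity.

\begin{proposition}\label{prop:det}
Let $\bar a$ take values in $[c_-,c_+]$ and satisfy $|\bar a(z)-\bar a(z')|\lesssim|z-z'|/N$. Suppose that, for some $B\ge1$ and some function $\chi$ which is Lipschitz in time,
\[
\partial_t\chi+a\Delta\chi=1-a/\bar a+e,\qquad\|\chi\|_\infty\le B,\qquad\|e\|_{2,\ell}\le\beta .
\]
If $(\beta+B/\ell+\ell/N)\log N$ is sufficiently small, then $\|K^+\|_{L^\infty\to L^\infty}\lesssim B\ell^{(d+2)/2}\log N$. The same bound holds for $K^-$ if $\partial_t\chi$ is replaced by $-\partial_t\chi$.
\end{proposition}

\begin{proof}
Let $h=K^+f$ with $\|f\|_\infty\le1$, and put $\cN(t)=\|1_{[0,t]}h\|_{2,\ell}$. Fix $z_0=(s_0,x_0)$ with $s_0\le s_1$, and write $a_*=\bar a(z_0)$. For $t\le s_0$ let $\psi(t,x)=a_*\Delta\mathsf p_{\ell^2+a_*(s_0-t)}(x-x_0)$. All space-time integrals below are over $[0,s_0]\times\mathbb Z^d$. Duhamel's formula with the constant coefficient $a_*$ reads
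\begin{equation}\label{duh}
A_\ell h(z_0)=\int\big[(a/a_*-1)h+f/a_*\big]\psi,
\end{equation}
and by assumption
\[
a/a_*-1=e-(\partial_t+a\Delta)\chi+O(|z-z_0|/N).
\]
Put $\sigma=(\ell^2+s_0-t)^{1/2}$ and $\cG=\sigma^{-d-2}(1+|x-x_0|/\sigma)^{-d-2}$. By \eqref{heat}, $|\psi|+\ell|\nabla\psi|+\ell|\partial_t\psi|\lesssim\cG$. The function $\cG$ varies by a bounded factor on each ball of radius $\ell$, and $\int\cG\lesssim\log N$. Hence the terms of \eqref{duh} containing $f$ and $e$ are $\lesssim\log N\,(1+\beta\cN(s_1))$.

Next, $\sum_x\cG|z-z_0|\lesssim\sigma^{-1}$. Splitting the time integral at $s_0-rN^2$, with $r>0$ to be chosen, we find
\[
N^{-1}\int\cG\,|z-z_0|\,|h|\lesssim(\sqrt r+\ell/N)\,\cN(s_1)+\cN(s_1-rN^2).
\]
For the corrector term we test the equation for $h$ with $\chi\psi$:
\[
\int h\psi\,(\partial_t+a\Delta)\chi=\sum_x(h\chi\psi)(s_0,x)-\int f\Delta(\chi\psi)-\int h\big[\chi\partial_t\psi+a(\Delta(\chi\psi)-\psi\Delta\chi)\big].
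\]
Since $(\Delta(\chi\psi)-\psi\Delta\chi)(x)=\sum_{y\sim x}\chi(y)(\psi(y)-\psi(x))$, the two integrals on the right are $\lesssim B\log N\,(1+\cN(s_1)/\ell)$. The boundary term is bounded by the spatial convolution of $|h(s_0)|$ with a kernel of mass $O(B\ell^{-2})$. As a function of $z_0$, its $\|\cdot\|_{2,\ell}$-norm on $[0,s_1]$ is therefore $\lesssim B\ell^{-2}\cN(s_1)$.

We insert these bounds in Lemma \ref{lem:meyers} on $[0,s_1]$ and obtain
\[
\cN(s_1)\lesssim B\log N+\big[(\beta+B/\ell)\log N+\sqrt r+\ell/N\big]\cN(s_1)+\cN(s_1-rN^2).
\]
For a small fixed $r$ the middle term is absorbed. Iterating $\lceil T/r\rceil$ times gives $\|h\|_{2,\ell}\lesssim B\log N$. Finally, the equation gives $|\partial_th(t,x)|\lesssim1+\sum_{|y-x|\le1}|h(t,y)|$, so that $\|h\|_\infty\lesssim1+\|h\|_{2,1}\lesssim1+\ell^{(d+2)/2}\|h\|_{2,\ell}$. The claim for $K^-$ follows by reflecting time.
\end{proof}

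\subsection{A diffusion with exact local Gibbs marginals}
We return to macroscopic units. The \emph{reference process} of the profile $\lambda$ is the solution of
\begin{equation}\label{ref}
d\tilde\phi=\Delta\big(V'(\tilde\phi)-\lambda\big)dt+\partial_t\lambda\;\tau_\lambda(\tilde\phi)\,dt+dM,\qquad\tilde\phi(0,x)=\tr_{\lambda(0,x)}(\zeta_x).
\end{equation}

\begin{lemma}\label{lem:ref}
For each $t$, the law of $\tilde\phi(t)$ is $\nu_{\lambda(t)}:=\bigotimes_x\nu_{\lambda(t,x)}$. The reversed process $\tilde\phi(T-\cdot)$ has the law of the reference process of the profile $\lambda(T-\cdot)$. Moreover, $d\tilde\phi=(\Delta V'(\tilde\phi)+J+S)dt+dM$, where
\begin{equation}\label{S}
S=S^0+O(N^{-2}),\qquad S^0=\partial_t\lambda\,\big(\tau_\lambda(\tilde\phi)-\Psi''(\lambda)\big).
\end{equation}
For each $t$, the variables $S^0(t,x)$ are bounded, centered and independent.
\end{lemma}

\begin{proof}
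For frozen $\lambda$, the first drift in \eqref{ref} and the noise form a diffusion which is reversible for $\bigotimes_x\nu_{\lambda(x)}$. By \eqref{stein}, the flow of the second drift from time $t$ to time $t'$ is $\tr_{\lambda(t')}\circ\tr_{\lambda(t)}^{-1}$. This map is invertible and sends $\nu_{\lambda(t)}$ to $\nu_{\lambda(t')}$. The splitting scheme which alternates these two evolutions thus has the stated marginals at the grid times, and its time reversal is a splitting scheme for the reversed profile. The coefficients are Lipschitz, so both schemes converge for fixed $N$ as the step tends to zero. The remaining claims follow from admissibility and \eqref{stein}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MR}]
For $a=\bar a$, apply Proposition \ref{prop:det} with $\chi=e=0$ and $\ell=N^\alpha$.

\textbf{Step 1. The reference process.} We show that $\MR(\tilde a)\prec1$ for $\tilde a=V''(\tilde\phi)$, working in microscopic units. Let $\ell_0=N^\alpha$ with $\alpha$ small, and let $s=\ell_0^{-1/4}$. Let $\tilde\phi^s$ be the reference process of $\lambda+s$, with the same $\zeta$ and $M$. The difference quotient $q=(\tilde\phi^s-\tilde\phi)/s$ solves
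\[
\partial_tq=\Delta(a^sq)+O(N^{-2}/s),\qquad|q(0)|\lesssim1,\qquad a^s=\int_0^1V''(\tilde\phi+rsq)\,dr .
\]
Note that $sa^sq=V'(\tilde\phi^s)-V'(\tilde\phi)$. At a fixed point $(t,x)$, each of $A_{\ell_0}\tilde\phi$, $A_{\ell_0}\tilde\phi^s$, $A_{\ell_0}V'(\tilde\phi)$ and $A_{\ell_0}V'(\tilde\phi^s)$ is a weighted sum of independent variables, by Lemma \ref{lem:ref}. Each therefore differs from its mean by $O_\prec(\ell_0^{-d/2})=O_\prec(s^2)$. The time increments of \eqref{ref} have $L^p(\Prob)$-norm at most $C_pN^C|t-t'|^{1/2}$. Kolmogorov's criterion and a polynomially fine grid make these bounds uniform in $(t,x)$. Since $\nu_\lambda$ has mean $\Psi'(\lambda)$ and $\int V'd\nu_\lambda=\lambda$, we get
\begin{equation}\label{avg}
\|A_{\ell_0}q-1/\bar a\|_\infty+\|A_{\ell_0}(a^sq)-1\|_\infty\prec s,\qquad\|q\|_\infty\prec1/s .
\end{equation}
Lemma \ref{lem:meyers} now gives $\|q\|_{p_0,\ell_0}\lesssim1$ w.o.p. Define
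\[
\chi=-\int_0^{\ell_0^2}e^{r\Delta}q\,dr .
\]
Then $\Delta\chi=(1-A_{\ell_0})q$ and $\partial_t\chi=(1-A_{\ell_0})(a^sq)+O(\ell_0^2N^{-2}/s)$. By \eqref{avg},
\[
-\partial_t\chi+\tilde a\Delta\chi=1-\tilde a/\bar a+e,\qquad e=(\tilde a-a^s)q+O_\prec(s).
\]
We have $|\tilde a-a^s|\lesssim\min(1,s|q|)\le(s|q|)^{p_0/2-1}$. Hence, w.o.p., $\|e\|_{2,\ell_0}\le s^{p_0/4-1/2}$ and $\|\chi\|_\infty\le\ell_0^3$. Proposition \ref{prop:det} with $B=\ell_0^3$ and $\ell=\ell_0^4$ yields
\[
\|K^-\|_{L^\infty\to L^\infty}\lesssim N^{(2d+7)\alpha}\log N\qquad\text{w.o.p.}
\]
The operator $K^+$ is the operator $K^-$ of the reversed process, so by Lemma \ref{lem:ref} it obeys the same bound. As $\alpha$ is arbitrary and $\MR\lesssim N^{d+2}$, we conclude that $\MR(\tilde a)\prec1$.

\textbf{Step 2. The true process.} In macroscopic units, $y=\phi-\tilde\phi$ solves $\partial_ty=\Delta(\tilde ay+O(y^2))-S$ with $y(0)=0$. Let $v(t)=\int_0^te^{(t-r)\Delta}S(r)dr$. By Minkowski's inequality and the independence in Lemma \ref{lem:ref}, for every $p<\infty$,
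\[
\|v(t,x)\|_{L^p(\Prob)}\lesssim N^{-2}+\int_0^T\big(N^{-d/2}+(1+N^2r)^{-d/4}\big)dr\lesssim N^{-1/2}.
\]
Since $|\partial_tv|\lesssim N^2$, it follows that $\|v\|_\infty\prec N^{-1/2}$. By \eqref{gen}, the continuous function $\mathsf y(t)=\sup_{[0,t]\times\T_N^d}|y|$ satisfies $\mathsf y\lesssim\MR(\tilde a)(\|v\|_\infty+\mathsf y^2)$ and $\mathsf y(0)=0$. Hence $\|y\|_\infty\le N^{-1/4}$ w.o.p. The theorem follows from \eqref{pert} and \eqref{Kp}.
\end{proof}

\section{The expansion coefficients}\label{sec:MFT}

For $\theta\in\Theta$, let $\rho=\rho^\theta$ and $\bar a=\Phi'(\rho)$. Define
\begin{equation}\label{adj}
g(t)=\sum_{i:\,t_i\ge t}g_i(t),\qquad\text{where }\partial_tg_i+\bar a\Delta g_i=0,\quad g_i(t_i)=\varphi_i,
\end{equation}
and set $\vartheta=\vartheta(\theta)=(g(0),2g)\in\Theta$. By classical parabolic theory \cite{LSU}, $\rho$ and $g$ are smooth on each time interval. They depend smoothly on $\theta$, with derivatives bounded on bounded subsets of $\Theta$. Put
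\[
\Lambda_0(s)=\int\big[\Psi(\lambda_0+sg(0))-\Psi(\lambda_0)-sg(0)\Psi'(\lambda_0)\big]+s^2\|\nabla g\|_2^2 .
\]
We define smooth functions $c_k$ on $\Theta$ by $c_1=\cF$ and, for $k\ge2$, by the recursion
\begin{equation}\label{rec}
\sum_{j=0}^{k-1}\binom kj(-\partial_s)^jc_{k-j}\big(\theta+s\vartheta(\theta)\big)\Big|_{s=0}+(-1)^k\Lambda_0^{(k)}(0)=0 .
\end{equation}

\begin{lemma}\label{lem:MFT}
For every $n$, we have $\Lambda(z;\theta)=\sum_{k=1}^nc_k(\theta)z^k/k!+O(|z|^{n+1})$ as $z\to0$.
\end{lemma}

\begin{proof}
For $\theta'\in\Theta$, let $\rho'=\rho^{\theta'}$ and $\mathcal L(\theta')=\int g(0)(\rho'-\rho)(0)+\iint\nabla g\cdot\nabla(H'-H)$. Direct computation gives
\begin{equation}\label{Itilt}
I(\theta'|\theta+s\vartheta)=I(\theta'|\theta)-s\mathcal L(\theta')+\Lambda_0(s).
\end{equation}
Testing the equation for $\rho'-\rho$ with $g$, we find
\begin{equation}\label{Fexp}
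\cF(\theta')=\cF(\theta)+\mathcal L(\theta')+\mathcal R(\theta'),\qquad\mathcal R(\theta')=\iint\Delta g\,\big[\Phi(\rho')-\Phi(\rho)-\bar a(\rho'-\rho)\big].
\end{equation}
The $L^2$-bound in \eqref{Kp} and \eqref{gen} give $|\mathcal R(\theta')|\lesssim\|\rho'-\rho\|_2^2\lesssim I(\theta'|\theta)$. Take $s=-z$ in \eqref{Itilt}. Then
\[
z\cF(\theta')-I(\theta'|\theta-z\vartheta)=z\cF(\theta)-\Lambda_0(-z)+z\mathcal R(\theta')-I(\theta'|\theta),
\]
and for small $|z|$ this is maximal at $\theta'=\theta$. We obtain the exact identity
\begin{equation}\label{exact}
\Lambda\big(z;\theta-z\vartheta(\theta)\big)=z\cF(\theta)-\Lambda_0(-z).
\end{equation}
The recursion \eqref{rec} says that $\sum_{k\le n}c_k(\theta)z^k/k!$ satisfies \eqref{exact} up to $O(|z|^{n+1})$. So the claimed expansion holds at the point $\theta-z\vartheta(\theta)$, uniformly for bounded $\theta$.

Given $\theta$, put $\theta_0=\theta$ and $\theta_{j+1}=\theta+z\vartheta(\theta_j)$. By induction, $\theta_{j+1}-\theta_j=O(|z|^{j+1})$ in every seminorm. Hence $\theta_n-z\vartheta(\theta_n)=\theta+O(|z|^{n+1})$. It remains to see that $\Lambda(z;\cdot)$ is Lipschitz on bounded sets for small $|z|$. By \eqref{Fexp}, $|\cF(\theta')|\lesssim1+I(\theta'|\theta)$, so the supremum in \eqref{Lambda} can be restricted to $\theta'$ of bounded cost. For such $\theta'$, the map $\theta\mapsto I(\theta'|\theta)$ is uniformly Lipschitz.
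\end{proof}

\section{A criterion for higher order fluctuations}\label{sec:crit}

\subsection{Tree estimates}
Both models are functionals of the Gaussian input $\mathsf w=(\zeta,M)$. Its Cameron--Martin space $\cH$ consists of pairs $v=(v_0,v_1)$. Here $v_0$ is a function on $\T_N^d$, and $v_1$ is a space-time function on the lattice or on the torus, according to the model. We identify $v_1$ with $v_1$ minus its spatial mean. The vector $v$ acts by $\zeta\mapsto\zeta+v_0$ and $M\mapsto M-2\int_0^\cdot\Delta v_1$. The Cameron--Martin inner product is $\eps^{-1}(v,v')$, where
\[
(v,v')=\la v_0,v_0'\ra+2\int_0^T\la\nabla v_1,\nabla v_1'\ra\,dt .
\]
We write $\|v\|^2=(v,v)$ and $\|v\|_p=\|v_0\|_p+\|v_1\|_p$. The Poincar\'e inequality gives $\|v\|_2\lesssim\|v\|$. The gradient of a functional $X$ is defined by $DX[v]=(\grad X,v)$. For $1<p<\infty$ with conjugate exponent $p'$,
\begin{equation}\label{dual}
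\|w\|_p\lesssim\sup\{(w,v):\|v\|_{p'}\le1\},
\end{equation}
because the right side controls $\|w_0\|_p+\|\Delta w_1\|_p$, and $\Delta^{-1}$ is bounded on $L^p$-functions of mean zero.

\begin{definition}
A Malliavin smooth functional $X$ is \emph{tame} if, for all $j\ge1$ and all $p_1,\dots,p_j\in(1,\infty)$ with $\sum_i1/p_i<1$,
\[
|D^jX[v^1,\dots,v^j]|\prec\prod_{i=1}^j\|v^i\|_{p_i}.
\]
\end{definition}

The Gaussian $L^q$-Poincar\'e inequality states that $\|X-\E X\|_{L^q(\Prob)}\le C_q\eps^{1/2}(\E\|\grad X\|^q)^{1/q}$. Thus $|X-\E X|\prec\eps^{1/2}$ for tame $X$.

For $t\in[0,1]$, let $\mathsf P_tG(\mathsf w)=\E'G(t\mathsf w+\sqrt{1-t^2}\,\mathsf w')$, where $\mathsf w'$ is an independent copy of $\mathsf w$. Define
\[
\Gamma_1=X,\qquad\Gamma_{k+1}=\eps\int_0^1(\grad X,\mathsf P_t\grad\Gamma_k)\,dt .
\]
By \cite{NP}, for smooth $\psi$ with bounded derivatives,
\begin{equation}\label{NP}
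\E[\Gamma_k\psi(X)]=\E\Gamma_k\,\E\psi(X)+\E[\Gamma_{k+1}\psi'(X)],\qquad\kappa_k(X)=(k-1)!\,\E\Gamma_k .
\end{equation}

\begin{lemma}\label{lem:tree}
Let $X$ be tame and $k\ge2$. Then $\E|\Gamma_k|\prec\eps^{k-1}$. If in addition $\E\|\grad X\|^2\prec\varpi$ for some $\varpi\in[\eps,1]$, then $\E|\Gamma_k|\prec\eps^{k-1}\varpi$.
\end{lemma}

\begin{proof}
By a tree contraction we mean the following. Take a tree with $k$ vertices, place $D^{\deg i}X(\mathsf w_i)$ at the vertex $i$, and contract along the edges with $(\cdot,\cdot)$. The inputs $\mathsf w_i$ may be correlated, but each has the law of $\mathsf w$. We have $\grad\mathsf P_t=t\mathsf P_t\grad$. By the product rule and induction, $\eps^{1-k}\Gamma_k$ is a sum of $(k-1)!$ averages of tree contractions, with weights at most one. It suffices to bound the first absolute moment of one contraction.

The first claim follows from the second with $\varpi=1$. For $k=2$, use the Cauchy--Schwarz inequality. For $k\ge3$, choose two leaves, labelled $1$ and $2$, and root the tree at the neighbour of leaf $2$. For each vertex $i$ other than the root, define $w^i\in\cH$ recursively by
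\[
(w^i,v)=D^{\deg i}X(\mathsf w_i)\big[(w^c)_{c\text{ child of }i},\,v\big].
\]
Let $\beta>0$ be small. Put $1/p_1=1/2$ and $1/p_2=1/2-k\beta$. For the other $i$, let $1/p_i$ be $\beta$ times the number of vertices in the subtree of $i$, plus $1/2$ if this subtree contains leaf $1$. At each such $i$ we have $\sum_c1/p_c+1/p_i'\le1-\beta$, and at the root we have $\sum_c1/p_c<1$. Tameness and \eqref{dual} give $\|w^i\|_{p_i}\prec\prod_c\|w^c\|_{p_c}$, where the empty product is $1$. Hence the contraction is at most $Z\|w^1\|_2\|w^2\|_{p_2}$ in absolute value, for some $Z\prec1$.

Since $\|w^2\|_4\prec1$, interpolation gives $\|w^2\|_{p_2}\prec\|w^2\|_2^{1-4k\beta}$. Both $w^1$ and $w^2$ have the law of $\grad X$. By H\"older's inequality, the first absolute moment of the contraction is $\prec\varpi^{1-2k\beta}$. As $\beta$ is arbitrary and $\varpi\ge N^{-d}$, this proves the lemma.
\end{proof}

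\subsection{The criterion}
In both models, the observable is a fixed functional of $\phi(0)$ and of the total forcing $\bar M=M-\int_0^\cdot\Delta H$. The parameter $\theta$ enters only through the law $\Prob^\theta$ of this pair. With $g$ from \eqref{adj}, let
\[
L_\theta=\la g(0),\phi(0)\ra+\int_0^T\la g,d\bar M\ra .
\]
This functional is tame under each $\Prob^{\theta'}$, because $\max_x|\tr^{(j)}(\zeta_x)|\prec1$ for all $j\geq1$. By the Cameron--Martin theorem,
\begin{equation}\label{tilt}
d\Prob^{\theta+s\vartheta(\theta)}=\exp\big(\eps^{-1}[s(L_\theta-\E^\theta L_\theta)-\Lambda_{0,N}(s)]\big)\,d\Prob^\theta .
\end{equation}
Here $\Lambda_{0,N}$ is $\Lambda_0$ with the first integral replaced by a Riemann sum and, in the lattice model, with the discrete gradient. The derivatives of $\Lambda_{0,N}-\Lambda_0$ at $0$ are $O(N^{-2})$ for the lattice model, and $O(N^{-D})$ for every $D$ for the SPDE.

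\begin{proposition}\label{prop:crit}
Let $(G,\varpi)$ be either $(F,\omega)$ or $(\hat F,\hat\omega)$. Suppose that, uniformly for $\theta$ in bounded sets:
\begin{enumerate}
\item[(a)] $|\E^\theta G-\cF(\theta)|\prec\varpi$;
\item[(b)] for each $D$ there is a functional $X$, tame under $\Prob^\theta$, such that $|G-X|\prec N^{-D}$ and $\E^\theta\|\grad(X-L_\theta)\|^2\prec\varpi$.
\end{enumerate}
Then $|\eps^{1-k}\kappa_k(G)-c_k(\theta)|\prec\varpi$ for all $k\ge1$. Under H3, the expansion \eqref{edge} holds for $G$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Cumulants.} We argue by induction on $k$, uniformly on bounded sets. The case $k=1$ is (a). Let $k\ge2$, fix $\theta$, and write $L=L_\theta$ and $\vartheta=\vartheta(\theta)$. For $i<k$ and $|s|\le1$, put
\[
\mathcal K_i(s)=\eps^{1-i}\kappa_i^{\theta+s\vartheta}(G),\qquad\mathcal D_i(s)=\mathcal K_i(s)-c_i(\theta+s\vartheta).
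\]
By \eqref{tilt}, $\mathcal K_i^{(j)}(s)$ is $\eps^{1-i-j}$ times the joint cumulant, under $\Prob^{\theta+s\vartheta}$, of $i$ copies of $G$ and $j$ copies of $L$. Use (b) at the parameter $\theta+s\vartheta$ with $D$ large, apply Lemma \ref{lem:tree} to linear combinations of $X$ and $L$, and polarize. This gives $\|\mathcal D_i^{(n)}\|_\infty\prec1$ for all $n\geq1$. By induction, $\|\mathcal D_i\|_\infty\prec\varpi$. The interpolation inequality on $[-1,1]$,
\[
\|\mathcal D_i^{(j)}\|_\infty\le C_n\big(\|\mathcal D_i\|_\infty+\|\mathcal D_i\|_\infty^{1-j/n}\|\mathcal D_i^{(n)}\|_\infty^{j/n}\big),
\]
holds for all $n>j$. Taking $n$ large yields $|\mathcal D_i^{(j)}(0)|\prec\varpi$ for every $j$. By multilinearity,
\[
\eps^{1-k}\kappa_k(G-L)=\eps^{1-k}\kappa_k(G)+\sum_{j=1}^{k-1}\binom kj(-1)^j\mathcal K_{k-j}^{(j)}(0)+(-1)^k\Lambda_{0,N}^{(k)}(0).
\]
The left side is $O_\prec(\varpi)$ by (b) and Lemma \ref{lem:tree}. Comparison with \eqref{rec} completes the induction.

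\textbf{Step 2. Low frequencies.} Assume H3, so that $\|\nabla g\|_2>0$. The recursion gives $c_2=\Lambda_0''(0)\geq2\|\nabla g\|_2^2$, so $\Var G$ is of order $\eps$. With $D$ large in (b), it suffices to prove \eqref{edge} for $X$. Let $Y$ now denote the standardization of $X$, and let $\mathsf f(\xi)=\E e^{i\xi Y}$ and $Q(\xi)=\sum_{k=2}^{n'}\kappa_k(Y)(i\xi)^k/k!$. Iterating \eqref{NP} for $Y$ and using Lemma \ref{lem:tree}, we obtain
\[
\mathsf f'(\xi)=Q'(\xi)\mathsf f(\xi)+O_\prec\big(|\xi|^{n'}\eps^{(n'-1)/2}\big).
\]
For $k\ge3$, Step 1 gives $|\kappa_k(Y)|\lesssim\eps^{k/2-1}$. Therefore $Q(\xi)+\xi^2/2$ is bounded for $|\xi|\le N^{1/8}$. In this range, variation of constants yields
\[
|\mathsf f(\xi)-e^{Q(\xi)}|\prec|\xi|^{n'+1}\eps^{(n'-1)/2}\le|\xi|\,N^{\frac12-\frac{3n'}8}.
\]
For $n'\geq n+2$, Taylor's formula gives in the same range
\[
\Big|e^{Q(\xi)}-e^{-\xi^2/2}\sum_{j\le n}\eps^{j/2}\mathcal E_j(i\xi)\Big|\lesssim\eps^{(n+1)/2}|\xi|(1+|\xi|)^Ce^{-\xi^2/2}.
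\]

\textbf{Step 3. High frequencies.} Let $v=(0,g)$, and let $\partial$ be the derivative along $\eps^{1/2}v$. This vector has Cameron--Martin norm $\|v\|$, which is of order one. By (b), $\E DX[v]=\|v\|^2+o(1)$. By tameness, $\|\grad DX[v]\|\prec1$, so $DX[v]$ differs from its mean by $O_\prec(\eps^{1/2})$. Thus there is $c>0$ such that $\partial Y\geq2c$ w.o.p. Also $|\partial^jY|\prec1$ for all $j\geq1$.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,c]$ and $\chi=1$ on $[2c,\infty)$. We use $e^{i\xi Y}=(i\xi\,\partial Y)^{-1}\partial e^{i\xi Y}$ and integrate by parts $j$ times in $\E[\chi(\partial Y)e^{i\xi Y}]$. This gives $|\mathsf f(\xi)|\prec|\xi|^{-j}+N^{-D'}$ for all $j$ and $D'$. Hence $\mathsf f$ is smaller than any power of $N^{-1}$ for $|\xi|\geq N^{1/8}$, and so is the Fourier transform of the Edgeworth density. Esseen's smoothing inequality \cite[XVI.3]{Fel}, with cutoff $\eps^{-(n+1)/2}$ and with $n'$ large, proves \eqref{edge}.
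\end{proof}

\section{Higher order fluctuations for the lattice model}\label{sec:lat}

We verify (a) and (b) for $G=X=F$. For admissible data, let $a=V''(\phi)$, and define $g^N$ by \eqref{adj} on the lattice, with $a$ in place of $\bar a$. For each realization, every solution of \eqref{lin} with $S=0$ satisfies
\begin{equation}\label{duality}
\sum_i\la h(t_i),\varphi_i\ra=\la g^N(0),h(0)\ra+\int_0^T\la\Delta g^N,f\ra\,dt .
\end{equation}
The function $\Delta g_i^N$ solves $-\partial_th=\Delta(ah)$ with terminal value $\Delta\varphi_i$. The maximum principle, Theorem \ref{thm:MR} and the time-reversed form of \eqref{gen} give
\begin{equation}\label{gN}
\|g^N\|_\infty\lesssim1,\qquad\|\Delta g^N\|_\infty\prec1 .
\end{equation}

\subsection{Higher derivatives and the mean}

\begin{lemma}\label{lem:tame}
The observable $F$ is tame, and $\grad F=(\tr'(\zeta)g^N(0),g^N)$.
\end{lemma}

\begin{proof}
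For fixed $N$, $F$ is Malliavin smooth by H1. For nonempty $A\subset\{1,\dots,j\}$, let $h_A=D^{|A|}\phi[(v^i)_{i\in A}]$. It solves \eqref{lin} with $S=0$, with initial value $\tr^{(|A|)}(\zeta)\prod_{i\in A}v_0^i$, and with
\[
f_{\{i\}}=-2v_1^i,\qquad f_A=\sum_\pi V^{(|\pi|+1)}(\phi)\prod_{A'\in\pi}h_{A'}\quad(|A|\ge2).
\]
The sum is over the partitions $\pi$ of $A$ into at least two blocks. Let $1/p_A=\sum_{i\in A}1/p_i$. By induction on $|A|$, using \eqref{Kp}, \eqref{gen}, Theorem \ref{thm:MR} and H\"older's inequality,
\[
\|h_A(0)\|_{p_A}+\|f_A\|_{p_A}+\|h_A\|_{p_A}\prec\prod_{i\in A}\|v^i\|_{p_i}.
\]
Both claims now follow from \eqref{duality} and \eqref{gN}.
\end{proof}

\begin{lemma}\label{lem:mean}
For admissible data, $\big|\E F-\sum_i\la\Psi'(\lambda(t_i)),\varphi_i\ra\big|\prec\omega$. In particular, (a) holds.
\end{lemma}

\begin{proof}
By linearity, we may assume that $F=\la\phi(T),\varphi\ra$. Let $U(t,y)=\E[F\,|\,\phi(t)=y]$, and let $\partial_x$ denote the derivative in the coordinate $y(x)$. By Lemma \ref{lem:ref} and It\^o's formula for $U(t,\tilde\phi(t))$,
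\[
\la\Psi'(\lambda(T)),\varphi\ra-\E F=\int_0^T\sum_x\E\big[S(t,x)\,\partial_xU(t,\tilde\phi(t))\big]dt .
\]
The maximum principle gives $|\partial_xU|\lesssim\eps$, so the error term in \eqref{S} contributes $O(N^{-2})$. The variable $S^0(t,x)$ is a bounded centered function of $\tilde\phi(t,x)$, and $\tilde\phi(t)$ has a product law. The $L^1$-Poincar\'e inequality in the coordinate $x$ thus gives
\[
|\E[S^0(t,x)\partial_xU]|\lesssim\int|\partial_x^2U(t,y)|\,\nu_{\lambda(t)}(dy).
\]
Consider the process started from $\nu_{\lambda(t)}$ at time $t$. Its data on $[t,T]$ are admissible. By \eqref{duality}, $\partial_x^2U$ is the conditional expectation of $\int_t^T\la\Delta g^N,V'''(\phi)h_x^2\ra$, where $h_x$ solves the homogeneous equation \eqref{lin} with $h_x(t)=1_{\{x\}}$. By \eqref{gen}, the $L^2$-bound in \eqref{Kp}, and \eqref{green},
\[
\|h_x\|_2^2\lesssim\int_0^T\|e^{r\Delta}1_{\{x\}}\|_2^2\,dr\lesssim\eps^2\sum_k(1+\mu_k)^{-1}\lesssim\eps\,\omega\log N .
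\]
We apply \eqref{gN} and sum over the $\eps^{-1}$ sites. Finally, the Riemann sums in the statement differ from $\cF(\theta)$ by $O(N^{-2})$ when $\lambda=\Phi(\rho^\theta)$.
\end{proof}

\subsection{The gradient of the remainder}
Let $\theta\in\Theta$, and put $\mathbf g^N=(g^N(0),g^N)$ and $\mathbf g=(g(0),g)$, viewed as elements of $\cH$. Since $\tr'$ is bounded, $\|\grad(F-L_\theta)\|\lesssim\|\mathbf g^N-\mathbf g\|$. Condition (b) therefore follows from Lemma \ref{lem:tame} and the next lemma.

\begin{lemma}\label{lem:grad}
We have $\E\|\mathbf g^N-\mathbf g\|^2\prec\omega$.
\end{lemma}

\begin{proof}
\textbf{Step 1. The variance.} In this step we differentiate with respect to $(\phi(0),M)$ instead of $(\zeta,M)$. The gradient of $F$ is then $\mathbf g^N$. By \eqref{duality}, its Hessian is
\[
\mathcal Q[v,v']=\int_0^T\la V'''(\phi)\Delta g^N,h_vh_{v'}\ra\,dt,
\]
where $h_v$ solves \eqref{lin} with $h_v(0)=v_0$, $f=-2v_1$ and $S=0$. Let $\mathcal Av$ be the solution of the same problem with $a\equiv1$. Then $h_v=\mathcal Av+K^+((a-1)\mathcal Av)$. Hence $\mathcal Q=\mathcal A^*\mathcal B\mathcal A$, where $\|\mathcal B\|_{L^2\to L^2}\lesssim\|\Delta g^N\|_\infty$.

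For $\psi\in L^2$ we have $\mathcal A^*\psi=(y(0),y)$, where $y(t)=\int_t^Te^{(r-t)\Delta}\psi(r)dr$. The energy identity gives $\|\mathcal A^*\psi\|^2=2\int\la y,\psi\ra dt$. So $\mathcal A\mathcal A^*$ has the kernel $e^{|t-r|\Delta}$. H\"older's inequality for Schatten norms and \eqref{green} yield
\[
\|\mathcal Q\|_{HS}^2\le\|\mathcal B\|^2\|\mathcal A\mathcal A^*\|_{HS}^2\prec\sum_k(1+\mu_k)^{-1}\prec\eps^{-1}\omega .
\]
We apply the Poincar\'e inequality for $(\phi(0),M)$ to each coordinate of $\mathbf g^N$ and find
\begin{equation}\label{var}
\E\|\mathbf g^N-\E\mathbf g^N\|^2\lesssim\eps\,\E\|\mathcal Q\|_{HS}^2\prec\omega .
\end{equation}

\textbf{Step 2. A perturbation of the data.} Let $b=\E g^N-g$ and $\mathbf b=(b(0),b)$. We must show that $\|\mathbf b\|^2\prec\omega$. The function $b$ is continuous in time, because the jumps at the times $t_i$ cancel. By \eqref{gN}, $\|b\|_\infty+\|\Delta b\|_\infty\prec1$. We will use the bound $\|\nabla f\|_\infty\lesssim\|f\|_\infty+\|\Delta f\|_\infty$, which follows from \eqref{heat}. Let $r$ solve the lattice equation
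\[
\partial_tr=\Delta(\bar ar-2b),\qquad r(0)=b(0).
\]
Then $\|r\|_2\lesssim\|\mathbf b\|$. The function $\mu=\bar ar$ satisfies
\[
\partial_t\mu=\bar a\Delta\mu-2\bar a\Delta b+(\partial_t\bar a/\bar a)\mu,
\]
so $\|\mu\|_\infty\prec1$ by the maximum principle. Applying $\Delta$, we see that $\Delta\mu$ solves \eqref{lin} with coefficient $\bar a$, with $S=0$, and with $\|f\|_\infty+\|\Delta\mu(0)\|_\infty\prec1$. Theorem \ref{thm:MR} gives $\|\Delta\mu\|_\infty\prec1$. Consequently, $|r|+|\partial_tr|+|\nabla r|\prec1$.

Let $s=N^{-\alpha}$ with $\alpha>0$ small, and define
\[
\lambda^s=\Phi(\rho+sr),\qquad J^s=J-\Delta(2sb+q),\qquad q=\Phi(\rho+sr)-\Phi(\rho)-s\bar ar .
\]
The quantity $\partial_t\Psi'(\lambda^s)-\Delta\lambda^s-J^s$ does not depend on $s$. For large $N$, the pair $(\lambda^s,J^s)$ is therefore admissible with a constant independent of $N$. Let $\phi^s$ be its process, with the same $(\zeta,M)$, and let $F^s$ be its observable.

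\textbf{Step 3. Two computations of $\E(F^s-F)$.} Applying Lemma \ref{lem:mean} twice, and testing the equation for $r$ with $g$, we get
\begin{equation}\label{first}
\E(F^s-F)=s\sum_i\la r(t_i),\varphi_i\ra+O_\prec(\omega)=s(\mathbf g,\mathbf b)+O_\prec(\omega).
\end{equation}
Here we used that $\partial_tg+\bar a\Delta_Ng=O(N^{-2})$ between the times $t_i$.

On the other hand, $y=\phi^s-\phi$ solves $\partial_ty=\Delta(V'(\phi^s)-V'(\phi)-2sb-q)$. We have $\E y(0)=sb(0)$ and, by \eqref{stein}, $|y(0)|\lesssim s|b(0)|$. Also $|q|\lesssim\min(s|r|,s^2r^2)$. The $L^2$-estimate gives $\|y\|_2\lesssim s\|\mathbf b\|$. Writing $V'(\phi^s)-V'(\phi)=ay+O(y^2)$ and using \eqref{duality}, we find
\[
F^s-F=\la g^N(0),y(0)\ra-2s\int_0^T\la\Delta g^N,b\ra\,dt+O\big(\|\Delta g^N\|_\infty s^2\|\mathbf b\|^2\big).
\]
We take expectations and bound the covariance of $g^N(0)$ and $y(0)$ by \eqref{var}:
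\[
\E(F^s-F)=s(\E\mathbf g^N,\mathbf b)+O_\prec\big(s\,\omega^{1/2}\|\mathbf b\|+s^2\|\mathbf b\|^2\big).
\]
Subtracting \eqref{first} gives $s\|\mathbf b\|^2\prec\omega+s^2\|\mathbf b\|^2$. Since $s=N^{-\alpha}$, the last term is absorbed for large $N$, and $\|\mathbf b\|^2\prec N^{\alpha}\omega$. As $\alpha$ is arbitrary, the lemma follows.
\end{proof}

\section{Higher order fluctuations for the SPDE}\label{sec:spde}

We verify (a) and (b) for $G=\hat F$. Let $K$ be the operator $K^+$ on $\T^d$ with the smooth coefficient $\bar a$. It is bounded on $L^p$ for $1<p<\infty$, by duality with the classical $W^{2,1}_p$-estimate \cite{LSU}. The map $\phi\mapsto\eps\sum_x\phi(x)\eta_\delta(\cdot-x)$ is bounded from $L^p(\T_N^d)$ to $L^p(\T^d)$ by Schur's test, since $\delta\ge1/N$. Let $Z$ solve
\[
dZ=\Delta\big(\bar aZ+H-\eta_\delta*H\big)dt+\eta_\delta*dM,\qquad Z(0)=u(0)-\rho(0).
\]
Let $Z^0$ solve the same problem with $\bar a\equiv1$. At each point, $Z^0-\E Z^0$ is the sum of a Gaussian variable and of independent sub-Gaussian variables. By Parseval's identity, its variance is $\lesssim\eps\delta^{-d}$. The mean $\E Z^0$ is $O(N^{-D})$ for every $D$, because $\rho(0)$ and $H$ are smooth in space and $1\ll\delta^{-1}\ll N$ polynomially. Since $Z=Z^0+K((\bar a-1)Z^0)$, we obtain $\|Z\|_p\prec\hat\omega^{1/2}$ for $1<p<\infty$.

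Put $\mathsf R(y)=\Phi(\rho+y)-\Phi(\rho)-\bar ay$. All its derivatives in $y$ are bounded, and
\[
|\mathsf R(y)|\lesssim|y|,\qquad|\mathsf R(y)-\mathsf R(y')|\lesssim(|y|+|y'|)|y-y'|.
\]
Define $y_0=0$ and $y_{n+1}=Z+K\mathsf R(y_n)$. By induction and H\"older's inequality, for $1<p<\infty$,
\[
\|y_n\|_p\prec\hat\omega^{1/2},\qquad\|y_{n+1}-y_n\|_p\prec\hat\omega^{(n+1)/2}.
\]
The function $\rho+y_{n+1}$ solves \eqref{SPDE} with the additional drift $\Delta(\mathsf R(y_n)-\mathsf R(y_{n+1}))$. The $H^{-1}$ energy estimate for the difference of the two equations gives
\[
\sup_{t\le T}\|u(t)-\rho(t)-y_{n+1}(t)\|_{H^{-1}}\lesssim\|y_{n+1}-y_n\|_2\prec\hat\omega^{(n+1)/2}.
\]
Testing the equations for $Z$ and $K\mathsf R(y_n)$ with $g$, and using $\eta_\delta*g=g+O(N^{-D})$, we conclude that
\[
\hat F=X+O_\prec(\hat\omega^{(n+1)/2}),\qquad X=\cF(\theta)+L_\theta-\E L_\theta+R_n,\qquad R_n=\int_0^T\la\Delta g,\mathsf R(y_n)\ra\,dt .
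\]
Since $|R_n|\lesssim\|y_n\|_2^2\prec\hat\omega$, condition (a) holds.

Let $1/p=\sum_i1/p_i<1$. The derivatives of $Z$ solve linear equations with the coefficient $\bar a$, so \eqref{gen} gives $\|D^jZ[v^1,\dots,v^j]\|_p\prec\prod_i\|v^i\|_{p_i}$. By the chain rule, H\"older's inequality and induction on $n$, the same bound holds for $y_n$ and $\mathsf R(y_n)$. Thus $X$ is tame. Finally, $|\mathsf R'(y)|\lesssim|y|$ gives
\[
|DR_n[v]|\lesssim\|y_n\|_2\|Dy_n[v]\|_2\prec\hat\omega^{1/2}\|v\| .
\]
As $\hat\omega$ is a negative power of $N$, condition (b) holds for $n$ large.

\begin{proof}[Proof of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}]
The hypotheses of Proposition \ref{prop:crit} have been verified for both models, and Lemma \ref{lem:MFT} identifies the numbers $c_k$. This proves Theorems \ref{thm1} and \ref{thm2}.

By Theorem \ref{thm1}, the coefficients of $\mathcal E_j$ and $\hat{\mathcal E}_j$ differ by $O_\prec(\omega+\hat\omega)$ for $j\ge1$, while $\mathcal E_0=\hat{\mathcal E}_0=1$. Subtracting the two expansions \eqref{edge} with $n=2$, and using $\eps\le\omega$, gives \eqref{cmp1}. The variables in \eqref{cmp2} are multiples of $Y$ and $\hat Y$, and the two factors equal $\sqrt{c_2}+O_\prec(\omega+\hat\omega)$. The Edgeworth approximation $\mathsf E$ in \eqref{edge} satisfies $\sup_y|y\mathsf E'(y)|\lesssim1$. Hence \eqref{cmp2} follows as well.
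\end{proof}

\section{Applications}\label{sec:app}

\begin{example}[The first non-Gaussian term]
Let $g$ be given by \eqref{adj}, and let $r=\partial_s\rho^{\theta+s\vartheta}|_{s=0}$. Thus
\[
\partial_tr=\Delta(\Phi'(\rho)r-2g),\qquad r(0)=\Psi''(\lambda_0)g(0).
\]
Then
\begin{equation}\label{c3}
c_2=\int\Psi''(\lambda_0)g(0)^2+2\iint|\nabla g|^2,\qquad
c_3=\int\Psi'''(\lambda_0)g(0)^3+3\iint\Phi''(\rho)\,r^2\Delta g .
\end{equation}
To see this, abbreviate $I'=I(\theta'|\theta+z\vartheta)$. By \eqref{Itilt} and \eqref{Fexp},
\[
\Lambda(z;\theta)=z\cF(\theta)+\Lambda_0(z)+\sup_{\theta'}\{z\mathcal R(\theta')-I'\}.
\]
The $L^2$-estimate gives $|\mathcal R(\theta')-\mathcal R(\theta+z\vartheta)|\lesssim|z|\sqrt{I'}+I'$. The supremum is therefore $z\mathcal R(\theta+z\vartheta)+O(z^4)=\frac{z^3}2\iint\Phi''(\rho)r^2\Delta g+O(z^4)$, which proves \eqref{c3}. Under H3, Theorems \ref{thm1} and \ref{thm2} give, in every dimension,
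\[
\Prob(Y\le y)=\mathsf N(y)-N^{-\frac d2}\frac{c_3}{6c_2^{3/2}}\mathsf N'''(y)+O\big(N^{-d}+N^{-\frac d2+\alpha}\omega\big).
\]
\end{example}

\begin{example}[The Gaussian approximation is not sufficient]
If $V$ is not quadratic, then $\Psi'''$ does not vanish identically. Let $F=\la\phi(T),\varphi\ra$ and $H=0$, and choose $\lambda_0$ and a non-constant $\varphi$ with $\int\Psi'''(\lambda_0)\varphi^3\ne0$. By \eqref{c3}, $c_3\neq0$ for small $T$. For instance, in $d=2$ the Gaussian approximation of $Y$ then has an error of exact order $N^{-1}$. By Theorem \ref{thm3}, the error of \eqref{SPDE} is $O(N^{-3+2\gamma+\alpha})$, where $\gamma$ and $\alpha$ can be taken arbitrarily small.
\end{example}

\end{document}
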